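\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{\bf Global Smooth Solutions to the Nonisothermal Korteweg System in Two and Three Dimensions with Large Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Global regularity for large data has recently been proved for the barotropic Navier--Stokes--Korteweg system in two and three dimensions. For the full system, which includes the temperature, the corresponding problem has to our knowledge remained open. We consider an ideal gas on the torus $\T^N$, $N=2,3$, with viscosity $\nu\rho$, capillarity $\nu^2/\rho$, and a heat conductivity bounded below by a multiple of $\theta^\lambda$. For $\lambda>(N-2)/2$, which is the whole energy-subcritical range, we prove that all smooth data with positive density and temperature generate a unique global smooth solution. No smallness or symmetry is assumed, and the adiabatic exponent is arbitrary. If the conductivity also has a positive lower bound, the solution converges exponentially to a constant state. The proofs combine density-weighted estimates for an effective velocity with the maximum principle and Nash's smoothing estimate.
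\end{abstract}

\section{Introduction}

In the theory of Dunn and Serrin \cite{DS}, a viscous, heat-conducting compressible fluid with internal capillarity obeys
\begin{equation}\label{full}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&(\rho u)_t+\dv(\rho u\otimes u)+\nabla p=\dv(\mathbb S+\mathbb K),\\
&(\rho E)_t+\dv\big((\rho E+p)u\big)=\dv\big(k\nabla\theta+(\mathbb S+\mathbb K)u+W\big).
\end{aligned}\right.
\end{equation}
We take $t>0$ and $x\in\T^N=\mathbb R^N/\mathbb Z^N$ with $N=2,3$. The unknowns are the density $\rho>0$, the velocity $u$ and the temperature $\theta>0$. The viscous stress, the Korteweg tensor and the interstitial work flux are
\begin{gather*}
\mathbb S=2\mu\,\D u,\qquad \D u=\tfrac12(\nabla u+\nabla u^{\top}),\qquad W=-\kappa\rho\,(\dv u)\nabla\rho,\\
\mathbb K=\Big(\rho\dv(\kappa\nabla\rho)+\tfrac12(\kappa-\rho\kappa')|\nabla\rho|^2\Big)I-\kappa\nabla\rho\otimes\nabla\rho .
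\end{gather*}
Here $\mu(\rho)$, $\kappa(\rho)$ and $k(\rho,\theta)$ are the coefficients of viscosity, capillarity and heat conduction. The gas is ideal and polytropic:
\begin{equation}\label{eos}
p=R\rho\theta,\qquad E=C_v\theta+\frac{|u|^2}{2}+\frac{\kappa}{2\rho}|\nabla\rho|^2,\qquad C_v=\frac{R}{\gamma-1},\quad R>0,\quad\gamma>1.
\end{equation}

In several dimensions, the existing theory of strong solutions to \eqref{full} is local in time or perturbative. See Kotschote \cite{Kot} for local well-posedness, and Hattori and Li \cite{HL} and Haspot \cite{Has09} for global solutions near constant states.

For large data, most results concern the barotropic system, in which $p=p(\rho)$ and the third equation is absent. Global weak solutions were studied by Bresch, Desjardins and Lin \cite{BDL}, J\"ungel \cite{Jun}, and Antonelli and Spirito \cite{AS}. Recently Huang, Meng and Zhang \cite{HMZ} proved that strong solutions on $\T^2$ and $\T^3$ are global for arbitrarily large non-vacuum data, with the coefficients \eqref{coef} below and suitable power-law pressures. The whole space and other families of coefficients are treated in \cite{HGL,GHMZ,HLZ}; see also \cite{GHL}. For the nonisothermal system in one dimension, Chen, He and Zhao \cite{CHZ} constructed global smooth solutions with large data for power-law coefficients with $k=\theta^\lambda$, $\lambda\ge1$. They also obtained the large-time behavior for some coefficients when $\gamma-1$ is small.

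We know of no global regularity theorem for \eqref{full} in dimension $N\ge2$ without a smallness assumption. The new obstacle is the viscous heating. It is quadratic in $\nabla u$, the energy controls it at best in $L^1$, and it acts back on the motion through the pressure. In one dimension an $L^1$ source still gives time integrability of $\sup_x\theta$, but for $N\geq2$ it does not. The purpose of this paper is to overcome this obstacle.

We now state our results. We assume that
\begin{equation}\label{coef}
\mu=\nu\rho,\qquad \kappa=\frac{\nu^2}{\rho}
\end{equation}
for a constant $\nu>0$, and that $k\in C^\infty((0,\infty)^2)$ satisfies
\begin{equation}\label{cond}
k(\rho,\theta)\ge k_0\theta^\lambda\quad\text{for some constants } k_0>0,\quad \lambda>\frac{N-2}{2}.
\end{equation}
By the continuity equation, the capillary energy $\Psi=\frac12\kappa|\nabla\rho|^2$ satisfies $\Psi_t+\dv(\Psi u)=\mathbb K:\nabla u+\dv W$. Hence, for smooth solutions, \eqref{full} is equivalent to
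\begin{equation}\label{sys}
\left\{\begin{aligned}
&\rho_t+\dv(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+R\nabla(\rho\theta)=2\nu\dv(\rho\,\D u)+\nu^2\dv(\rho\nabla^2\log\rho),\\
&C_v\rho(\theta_t+u\cdot\nabla\theta)+R\rho\theta\dv u=\dv(k\nabla\theta)+2\nu\rho|\D u|^2 .
\end{aligned}\right.
\end{equation}
We prescribe
\begin{equation}\label{data}
(\rho,u,\theta)|_{t=0}=(\rho_0,u_0,\theta_0)\in C^\infty(\T^N),\qquad \rho_0>0,\quad\theta_0>0 .
\end{equation}

\begin{Theorem}\label{T1}
Let $N\in\{2,3\}$, $\gamma>1$, and assume \eqref{cond}. Then \eqref{sys}--\eqref{data} has a unique solution $(\rho,u,\theta)\in C^\infty([0,\infty)\times\T^N)$ with $\rho,\theta>0$. For every $T>0$,
\begin{equation}\label{bounds}
C(T)^{-1}\le\rho(t,x),\ \theta(t,x)\le C(T)\qquad\text{on }[0,T]\times\T^N,
\end{equation}
where $C(T)$ depends only on $T$, the constitutive laws, and a bound for
$\|\log\rho_0\|_{H^3}+\|u_0\|_{H^2}+\|\log\theta_0\|_{L^\infty}$.
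\end{Theorem}

\begin{Remark}
We comment on the hypotheses.
\begin{itemize}
\item For $k=\theta^\lambda$, the equations are invariant under
$(\rho,u,\theta)\mapsto(L^{2\lambda}\rho,Lu,L^2\theta)(L^2t,Lx)$, which multiplies the energy by $L^{2\lambda+2-N}$. Thus \eqref{cond} is exactly the energy-subcritical range. The critical exponent $\lambda=(N-2)/2$ is not covered.
\item No upper bound on $k$ is needed. In three dimensions the theorem applies to the kinetic laws $\theta^\lambda$ with $\lambda>\frac12$, to the radiative law $1+\theta^3$, and to the conductivities $(1+\rho)(1+\theta^a)$, $a\ge2$, of \cite{BD}.
\item The relation \eqref{coef} between viscosity and capillarity is essential to the proof. We make no claim for other choices of $\mu$ and $\kappa$.
\end{itemize}
\end{Remark}

Our second theorem describes the large-time behavior. The conserved quantities determine the constants
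\[
M=\int\rho_0\,dx,\quad u_\infty=\frac1M\int\rho_0u_0\,dx,\quad E_0=\int(\rho E)|_{t=0}\,dx,\quad
\theta_\infty=\frac{E_0-\frac12M|u_\infty|^2}{C_vM}>0 .
\]

\begin{Theorem}\label{T2}
In addition to the hypotheses of Theorem \ref{T1}, assume $\inf k>0$. Then \eqref{bounds} holds with a constant independent of $T$. Moreover, there are positive constants $c$ and $C_j$, depending on the data, such that
\begin{equation}\label{decay}
\|(\rho-M,\ u-u_\infty,\ \theta-\theta_\infty)(t)\|_{C^j(\T^N)}\le C_je^{-ct}\qquad\text{for all }t\ge0,\ j\ge0 .
\end{equation}
\end{Theorem}

\begin{Remark}
Theorem \ref{T2} requires no smallness of the data or of $\gamma-1$. It covers $k=1+\theta^\lambda$, but not the pure power $k=\theta^\lambda$, for which we prove only Theorem \ref{T1}.
\end{Remark}

We next describe the proofs. Their plan comes from \cite{CHZ}. There, capillarity places the density gradient in the basic energy, and a second gradient estimate is drawn from the momentum equation. The method of Kanel' \cite{Kan} turns these estimates into pointwise bounds on the density. The temperature is bounded below by the maximum principle, and the growth of the conductivity supplies the integrability needed to control the pressure. For $\mu=\nu\rho$ the maximum principle of \cite[Lemma 2.7]{CHZ} needs no information on the density, and we use it unchanged. The second gradient estimate becomes an estimate for the effective velocity $w=u+\nu\nabla\log\rho$ of Bresch--Desjardins and J\"ungel \cite{BDL,Jun}.

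Kanel's inequality is one-dimensional, and we replace it in two steps. First, we estimate one more derivative of $(w,\nabla\log\rho)$ together with $\int\rho\theta^2$, using only the weight $\rho$. This closes by a linear Gronwall inequality in the range \eqref{cond} and bounds the density from above (Lemma \ref{Lkey}). Second, we show that $\theta\in L^2_tL^\infty_x$ \emph{before} any lower bound on the density is known (Lemma \ref{Ltheta}). These two lemmas are the main new ingredients. The second uses Nash's argument \cite{Nash} for the measure $\rho\,dx$, in which the convection term plays no role. It follows that the $L^q(\rho\,dx)$ norms of $w$ grow at most like $\sqrt q$, and this excludes vacuum.

Weighted $L^q$ estimates for an effective velocity were used by Haspot \cite{Has18}. The idea of excluding vacuum through a logarithmic relation between $w$ and $\inf\rho$ is due to \cite{HMZ}, where it is obtained by a Moser-type iteration. Testing the temperature equation with a small negative power of $\theta$ is a standard device \cite{Fei}. For Theorem \ref{T2} we follow Leray's approach to eventual regularity \cite{Ler}: we find one time at which the solution is close to equilibrium, and show that it stays close afterwards.

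We mention two related results for heat-conducting fluids without capillarity. Bresch and Desjardins \cite{BD} studied global weak solutions in the presence of a cold pressure. Lei and Song \cite{LS} obtained large strong solutions in two dimensions when the bulk viscosity grows with the density.

Theorem \ref{T1} is proved in Section 2, and Theorem \ref{T2} in Section 3.

\medskip
\noindent{\bf Notations.} Integrals without a domain are taken over $\T^N$. We write $\|\cdot\|_q$ for the $L^q$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\|g\|_{q,\rho}=(\int\rho|g|^q)^{1/q}$. The material derivative is $\dot g=g_t+u\cdot\nabla g$, so that $\frac{d}{dt}\int\rho g=\int\rho\dot g$. We use $(\nabla u)_{ij}=\partial_ju_i$, $(\dv F)_i=\partial_jF_{ij}$, summation over repeated indices, and Euclidean norms for all tensors. The letters $c,C$ denote positive constants, and $\eta>0$ is a small parameter.

\section{Proof of Theorem 1.1}

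Replacing $(t,u,\theta)$ by $(\nu t,u/\nu,R\theta/\nu^2)$ changes only $C_v$ and $k$, and preserves the hypotheses on $k$. We may therefore take $\nu=R=1$. Set
\[
\ell=\nabla\log\rho,\qquad w=u+\ell,\qquad U=(5w,\ell)\in\mathbb R^{2N}.
\]
Then $|u|+|w|+|\ell|\le C|U|$, and the same holds for the derivatives. Differentiating the continuity equation gives $\rho\dot\ell=-\dv(\rho\nabla u^{\top})$. We add this to the momentum equation and use the symmetry of $\nabla\ell$ to obtain
\begin{equation}\label{wl}
\rho\dot w-\dv(\rho\nabla w)=-\dv(\rho\theta I),\qquad
\rho\dot\ell-\dv(\rho\nabla\ell)=-\dv(\rho\nabla w^{\top}).
\end{equation}
The factor $5$ in $U$ serves to make the coupling term in the second equation small. In terms of $J=\rho w$, the first two equations of \eqref{sys} become
\begin{equation}\label{cons}
\rho_t-\Delta\rho=-\dv J,\qquad J_t-\Delta J=-\dv\mathbb F,\qquad \mathbb F=\rho w\otimes w+\rho\theta I .
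\end{equation}
The temperature equation reads
\begin{equation}\label{temp}
C_v\rho\dot\theta-\dv(k\nabla\theta)=\rho f,\qquad f=2|\D u|^2-\theta\dv u .
\end{equation}
Since $|\D u|^2\ge(\dv u)^2/N$, we have
\begin{equation}\label{fb}
f\ge-\frac N8\theta^2,\qquad |f|\le C(|\nabla U|^2+\theta^2).
\end{equation}

\begin{Proposition}[Local existence]\label{Ploc}
For data \eqref{data}, system \eqref{sys} has a unique smooth solution with $\rho,\theta>0$ on some interval $[0,t_1]$, $t_1>0$.
\end{Proposition}

\begin{proof}
Regard $r,w,\ell,\theta$ as independent unknowns, with $\rho=e^r$ and $u=w-\ell$. Consider \eqref{temp}, divided by $C_v\rho$, together with
\begin{gather*}
r_t-\Delta r=-(\dv w+u\cdot\ell),\qquad \ell_t-\Delta\ell=-\nabla(\dv w+u\cdot\ell),\\
w_t-\Delta w=(\ell-u)\cdot\nabla w-\nabla\theta-\theta\ell .
\end{gather*}
For $Y=(r,U,\theta)$ this has the form $Y_t=A^{ij}(Y)\partial_i\partial_jY+G(Y,\nabla Y)$ with smooth coefficients. The matrix $A^{ij}\xi_i\xi_j$ has a positive definite symmetric part for $\xi\ne0$. Such a system has a unique local smooth solution for smooth data \cite[Ch.~15, \S\S7--8]{Tay}. The difference $\ell-\nabla r$ solves the heat equation with zero data, so it vanishes. With $\ell=\nabla r$, the system is equivalent to \eqref{sys}.
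\end{proof}

The global result rests on the following estimates.

\begin{Proposition}[A priori estimates]\label{Papr}
Let $(\rho,u,\theta)$ be a smooth solution with $\rho,\theta>0$ on $[0,T]$, where $T\le T_0$ and
\[
\|\log\rho_0\|_{H^3}+\|u_0\|_{H^2}+\|\log\theta_0\|_\infty\le A_0 .
\]
Then $C^{-1}\le\rho,\theta\le C$ on $[0,T]\times\T^N$. For every $j\ge0$ and $\tau\in(0,T)$,
\[
\|(\rho,u,\theta)\|_{C^j([\tau,T]\times\T^N)}\le C_{j,\tau}.
\]
Apart from $j$ and $\tau$, the constants depend only on $T_0$, $A_0$ and the constitutive laws.
\end{Proposition}

In the lemmas below we work under the assumptions of Proposition \ref{Papr}. \emph{The constants in Lemmas \ref{Len}, \ref{LB} and \ref{LU} do not depend on $T_0$.} We fix
\[
\sigma=\begin{cases}\frac12,&N=3,\\ \min\{\frac\lambda2,\frac12\},&N=2,\end{cases}
\qquad m=1+\frac1\sigma,\qquad \delta=\min\Big\{\frac{\lambda-\sigma}{2},\frac12\Big\}>0 .
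\]
Then $m\ge3$, the conjugate exponent of $m$ is $1+\sigma$, and
\begin{equation}\label{sob}
\|g\|_{2m}\le C\|g\|_{H^1},\qquad \|g\|_\infty\le C\|g\|_{H^1}^{1-\sigma}\|g\|_{H^2}^{\sigma}.
\end{equation}
For $N=3$ these are the inequalities of Sobolev and Agmon. For $N=2$ the second follows from $H^{1+\sigma}\subset L^\infty$.

\begin{Lemma}[Basic energy estimates]\label{Len}
The mass $M$, the momentum, and the energy $E_0=\int\rho(\frac12|u|^2+\frac12|\ell|^2+C_v\theta)$ are conserved. Moreover,
\begin{equation}\label{basic}
\int\rho(|U|^2+\theta)+\|\sqrt\rho\|_{H^1}+\|\rho\|_m\le C,
\end{equation}
and for every $a>0$,
\begin{equation}\label{poin}
\|\theta^a\|_m\le C_a\Big(1+\int\theta^{a-2}|\nabla\theta|^2\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Conservation of mass and momentum is immediate. Multiply the momentum equation by $u$ and the identity $\rho\dot\ell=-\dv(\rho\nabla u^\top)$ by $\ell$. The capillary terms cancel, leaving
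\begin{equation}\label{mech}
\frac12\frac{d}{dt}\int\rho(|u|^2+|\ell|^2)=-\int\rho f .
\end{equation}
Together with \eqref{temp}, this shows that $E_0$ is conserved. Since $\nabla\sqrt\rho=\frac12\sqrt\rho\,\ell$, \eqref{basic} follows from \eqref{sob}.

By Chebyshev's inequality, the set $\{\theta\le2E_0/(C_vM)\}$ carries at least half of the mass. Its measure is therefore at least $(M/(2\|\rho\|))^2\ge c$. The function $g=\theta^{a/2}$ is bounded on this set, so the Poincar\'e--Sobolev inequality gives $\|g\|_{2m}\le C_a(1+\|\nabla g\|)$. This is \eqref{poin}.
\end{proof}

\begin{Lemma}[Lower bound of the temperature]\label{Llow}
We have $\theta\ge c$ on $[0,T]\times\T^N$. Consequently $k\ge c\theta^\sigma\ge c$.
\end{Lemma}

\begin{proof}
At a point where $\theta(t,\cdot)$ is minimal, \eqref{temp} and \eqref{fb} give $C_v\theta_t\ge-\frac N8\theta^2$. Hence
\[
\max_x\frac1{\theta(t,x)}\le\max_x\frac1{\theta_0(x)}+\frac{Nt}{8C_v}.
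\]
The bounds on $k$ follow from \eqref{cond} and $\sigma<\lambda$.
\end{proof}

The next lemma extracts integrability of the temperature from the growth of $k$. Put
\[
B(t)=1+\int\theta^{\lambda-\delta-1}|\nabla\theta|^2 .
\]

\begin{Lemma}\label{LB}
We have
\begin{equation}\label{Bb}
\|\theta^{1+\sigma}\|_m+\int\rho\theta^{2+\delta}\le CB(t),\qquad \int_0^TB\,dt\le C(1+T).
\end{equation}
\end{Lemma}

\begin{proof}
Since $\sigma+\delta\le\lambda-\delta$, inequality \eqref{poin} with $a=1+\lambda-\delta$ gives
$\|\theta^{1+\sigma}\|_m+\|\theta^{1+\sigma+\delta}\|_m\le CB$.
As $(1-\sigma)+\frac\sigma m+\frac1m=1$, H\"older's inequality and \eqref{basic} yield
\[
\int\rho\theta^{2+\delta}\le\Big(\int\rho\theta\Big)^{1-\sigma}\|\rho\|_m^\sigma\,\|\theta^{1+\sigma+\delta}\|_m\le CB .
\]
Now multiply \eqref{temp} by $\theta^{-\delta}$. By \eqref{cond} and \eqref{fb},
\[
\frac{C_v}{1-\delta}\frac{d}{dt}\int\rho\theta^{1-\delta}\ge\delta k_0(B-1)-\frac N8\int\rho\theta^{2-\delta}\ge cB-C .
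\]
In the last step we used $\theta^{2-\delta}\le\eta\theta^{2+\delta}+C_\eta$. Since $0\le\int\rho\theta^{1-\delta}\le C$, integration in time finishes the proof.
\end{proof}

We turn to the effective velocity.

\begin{Lemma}[Weighted estimates]\label{LU}
For every $q\ge2$,
\begin{equation}\label{wq}
\frac{d}{dt}\|w\|_{q,\rho}^2\le\frac{Nq}{2}\|\theta\|_{q,\rho}^2 .
\end{equation}
For $2\le q\le25$,
\begin{equation}\label{Uq}
\frac1q\frac{d}{dt}\int\rho|U|^q+\frac14\int\rho|U|^{q-2}|\nabla U|^2\le C\int\rho\theta^2|U|^{q-2},
\end{equation}
and hence $\frac{d}{dt}\|U\|_{q,\rho}^2\le C\|\theta\|_{q,\rho}^2$. Finally,
\begin{equation}\label{U2}
\frac12\frac{d}{dt}\int\rho|\nabla U|^2+\frac15\int\rho|\nabla^2U|^2
\le C\int\rho\big(|U|^2|\nabla U|^2+|\nabla\theta|^2+\theta^2|U|^2\big).
\end{equation}
\end{Lemma}

\begin{proof}
Let a vector field $g$ satisfy $\rho\dot g-\dv(\rho\nabla g)=-\dv(\rho F)$. Multiplication by $|g|^{q-2}g$ gives
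\[
\frac1q\frac{d}{dt}\int\rho|g|^q+\int\rho|g|^{q-2}\Big(|\nabla g|^2+(q-2)\big|\nabla|g|\big|^2\Big)
\le\int\rho|g|^{q-2}|F|\Big(|\nabla g|+(q-2)\big|\nabla|g|\big|\Big).
\]
By Young's inequality,
\begin{equation}\label{gq}
\frac1q\frac{d}{dt}\int\rho|g|^q+\frac12\int\rho|g|^{q-2}|\nabla g|^2\le\frac q4\int\rho|g|^{q-2}|F|^2 .
\end{equation}
Taking $g=w$, $F=\theta I$ and using H\"older's inequality, we get \eqref{wq}. For $g=U$ we have $F=(5\theta I,\nabla w^\top)$, so $|F|^2\le25N\theta^2+\frac1{25}|\nabla U|^2$. This gives \eqref{Uq}.

To prove \eqref{U2}, write the equation for $U$ as
\[
U_t-\Delta U=H,\qquad H=(\ell-u)\cdot\nabla U-F\ell-(5\nabla\theta,\nabla\dv w).
\]
Since $N\le3$,
\[
|\Delta U|\le\sqrt3\,|\nabla^2U|,\qquad |H|\le\frac{\sqrt3}{5}|\nabla^2U|+C\big(|U||\nabla U|+|\nabla\theta|+\theta|U|\big).
\]
Using $\rho_t=-\dv(\rho u)$ and $\nabla\rho=\rho\ell$, we integrate by parts to find
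\[
\frac12\frac{d}{dt}\int\rho|\nabla U|^2+\int\rho|\nabla^2U|^2
=\int\rho(u-\ell)_i\,\partial_jU\cdot\partial_i\partial_jU-\int\rho(\Delta U+\ell\cdot\nabla U)\cdot H .
\]
The part of the right side that is quadratic in $\nabla^2U$ is at most $\frac35\int\rho|\nabla^2U|^2$. Young's inequality applied to the remaining terms gives \eqref{U2}.
\end{proof}

The following lemma is the central estimate. With a constant $\Lambda\ge1$ to be fixed in the proof, set
\begin{align*}
\cE&=1+\int\rho\big(\Lambda|U|^4+|\nabla U|^2+C_v\theta^2\big),\\
\cD&=1+\int\rho\big(|\nabla^2U|^2+|U|^2|\nabla U|^2\big)+\int\theta^\sigma|\nabla\theta|^2 .
\end{align*}

\begin{Lemma}[Upper bound of the density]\label{Lkey}
We have
\begin{equation}\label{key}
\sup_{0\le t\le T}\big(\cE+\|\rho\|_\infty\big)+\int_0^T\cD\,dt\le C .
\end{equation}
\end{Lemma}

\begin{proof}
Multiplying \eqref{temp} by $\theta$ and using \eqref{fb} and Lemma \ref{Llow}, we get
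\[
\frac{C_v}2\frac{d}{dt}\int\rho\theta^2+c\int\theta^\sigma|\nabla\theta|^2\le C\int\rho\big(\theta|\nabla U|^2+\theta^3\big).
\]
Add this to \eqref{U2} and to $2\Lambda$ times \eqref{Uq} with $q=4$. Choose $\Lambda$ so large that the first term on the right of \eqref{U2} is absorbed. With $G=|U|^2+\theta$, the result is
\begin{equation}\label{EI}
\cE'+c\cD\le C+C\Big(\underbrace{\int\rho\theta^2G}_{I_1}+\underbrace{\int\rho|\nabla\theta|^2}_{I_2}+\underbrace{\int\rho\theta|\nabla U|^2}_{I_3}\Big).
\end{equation}
Since $\nabla^2\sqrt\rho=\sqrt\rho\,(\frac12\nabla\ell+\frac14\ell\otimes\ell)$, we have $\|\sqrt\rho\|_{H^2}^2\le C\cE$. By \eqref{sob}, \eqref{basic} and \eqref{poin},
\begin{equation}\label{rhoE}
\|\rho\|_\infty\le C\cE^\sigma,\qquad \|\theta^{2+\sigma}\|_m\le C\cD .
\end{equation}

\emph{Estimate of $I_1$.} The identity $\theta^2=(\theta^{1+\sigma})^\sigma(\theta^{2+\sigma})^{1-\sigma}$, together with \eqref{Bb} and \eqref{rhoE}, gives $\|\theta^2\|_m\le CB^\sigma\cD^{1-\sigma}$. Also,
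\[
\|\rho G\|_{1+\sigma}^{1+\sigma}\le\|\rho\|_\infty^\sigma\Big(\int\rho G\Big)^{1-\sigma}\Big(\int\rho G^2\Big)^\sigma\le C\cE^{\sigma(1+\sigma)} .
\]
Therefore $I_1\le\|\theta^2\|_m\|\rho G\|_{1+\sigma}\le C(B\cE)^\sigma\cD^{1-\sigma}$.

\emph{Estimate of $I_2$.} Since $\theta\ge c$ and $\sigma\le\lambda-\delta$, we have $\int\theta^{\sigma-1}|\nabla\theta|^2\le CB$. Hence
\[
I_2\le\|\rho\|_\infty\Big(\int\theta^{\sigma-1}|\nabla\theta|^2\Big)^\sigma\Big(\int\theta^{\sigma}|\nabla\theta|^2\Big)^{1-\sigma}\le C(B\cE)^\sigma\cD^{1-\sigma}.
\]

\emph{Estimate of $I_3$.} Let $Z=\sqrt\rho\,\nabla U$. Then $\|Z\|^2\le\cE$ and $|\nabla Z|\le\sqrt\rho\,(|\nabla^2U|+|U||\nabla U|)$. Thus $\|Z\|_{2m}^2\le C(\cE+\cD)$. H\"older's inequality gives
\[
I_3\le\|\theta^{1+\sigma}\|_m^{\frac1{1+\sigma}}\,\|Z\|^{\frac2{1+\sigma}}\,\|Z\|_{2m}^{\frac{2\sigma}{1+\sigma}}
\le C(B\cE)^{\frac1{1+\sigma}}(\cE+\cD)^{\frac\sigma{1+\sigma}} .
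\]

By Young's inequality and $B\ge1$, each $I_j$ is at most $\eta\cD+C_\eta B\cE$. For small $\eta$, \eqref{EI} becomes
\[
\cE'+c\cD\le CB\cE .
\]
Gronwall's inequality, \eqref{Bb} and \eqref{rhoE} now give \eqref{key}.
\end{proof}

To bound the temperature we regard \eqref{temp} as a linear equation, with $\rho$, $u$ and $k$ given functions of $(t,x)$. Let $S(t,s)$ be the solution operator of
\begin{equation}\label{lin}
C_v\rho\dot g=\dv(k\nabla g).
\end{equation}

\begin{Lemma}\label{Lnash}
For $1\le b<\infty$ and $0\le s<t\le T$,
\begin{equation}\label{nash}
\|S(t,s)g\|_\infty\le C(t-s)^{-\frac3{2b}}\|g\|_{b,\rho(s)} .
\end{equation}
The constant depends only on $C_v$, $M$, $\sup\rho$, $\inf k$ and an upper bound for $t-s$.
\end{Lemma}

\begin{proof}
The operator $S$ preserves positivity, constants, and $\int\rho g$. Let $g\ge0$ solve \eqref{lin} with $\int\rho g=1$, and put $y=\int\rho g^2$. Then $y'\le-c\|\nabla g\|^2$. Writing $\bar g=\int g$, we have
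$M\bar g\le1+\int\rho|g-\bar g|\le1+C\|\nabla g\|$.
Hence $\|g\|_6\le C(1+\|\nabla g\|)$, and
\[
y\le\|g\|_{1,\rho}^{4/5}\|g\|_{6,\rho}^{6/5}\le C(1+\|\nabla g\|^2)^{3/5}.
\]
Thus $y'\le C-cy^{5/3}$, which gives $y(t)\le C(t-s)^{-3/2}$. So $S(t,s)$ maps $L^1(\rho(s)dx)$ to $L^2(\rho(t)dx)$ with norm at most $C(t-s)^{-3/4}$.

If $C_v\rho\dot h=-\dv(k\nabla h)$, then $\int\rho gh$ is constant in time. After reversing time and the sign of $u$, this adjoint equation again has the form \eqref{lin}, and the continuity equation is preserved. By duality, $S(t,s)$ also maps $L^2(\rho(s)dx)$ to $L^\infty$ with norm at most $C(t-s)^{-3/4}$. Composing the two bounds at the midpoint proves \eqref{nash} for $b=1$. The general case follows from Jensen's inequality $|Sg|^b\le S|g|^b$.
\end{proof}

By Lemmas \ref{Llow}, \ref{Lkey}, \ref{Lnash} and Duhamel's formula,
\begin{equation}\label{duh}
\|\theta(t)\|_\infty\le\|\theta_0\|_\infty+C\int_0^t(t-s)^{-\frac3{2b}}\|f(s)\|_{b,\rho}\,ds .
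\end{equation}
No lower bound on $\rho$ has been used.

\begin{Lemma}\label{Ltheta}
We have
\begin{equation}\label{thinf}
\int_0^T\|\theta\|_\infty^{16/5}dt+\sup_{0\le t\le T}\|U\|_{25,\rho}\le C .
\end{equation}
\end{Lemma}

\begin{proof}
Let $2<q\le25$ and $\frac1b=\frac12+\frac1q$. We claim that
\begin{equation}\label{impl}
\int_0^T\|\theta\|_{q,\rho}^2dt\le C\quad\Longrightarrow\quad
\sup_{0\le t\le T}\|U\|_{q,\rho}+\int_0^T\|f\|_{b,\rho}^2dt\le C .
\end{equation}
The bound on $U$ follows from Lemma \ref{LU}. Integration by parts and H\"older's inequality give
\begin{align*}
\int\rho|\nabla U|^{2b}&=-\int U\cdot\partial_j\big(\rho|\nabla U|^{2b-2}\partial_jU\big)\\
&\le C\int\rho|U||\nabla U|^{2b-2}\big(|\nabla^2U|+|U||\nabla U|\big)
\le C\|U\|_{q,\rho}\|\nabla U\|_{2b,\rho}^{2b-2}\,\cD^{1/2}.
\end{align*}
Hence $\|\nabla U\|_{2b,\rho}^2\le C\|U\|_{q,\rho}\cD^{1/2}$. Moreover, $\|\theta^2\|_{b,\rho}\le\|\theta\|_{2,\rho}\|\theta\|_{q,\rho}$. By \eqref{fb} and \eqref{key}, this proves \eqref{impl}.

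We apply \eqref{impl} twice. Since $(2+\sigma)m=3+\sigma+2/\sigma>7$, estimates \eqref{rhoE} and \eqref{key} give $\|\theta\|_{7,\rho}^2\le C\cD$. So we may take $q=7$. The kernel in \eqref{duh} is then $t^{-27/28}\in L^1(0,T_0)$, and Young's convolution inequality yields $\int_0^T\|\theta\|_\infty^2dt\le C$.

We may now take $q=25$. The kernel is $t^{-81/100}\in L^{16/13}(0,T_0)$, and its convolution with an $L^2$ function lies in $L^{16/5}$. This proves \eqref{thinf}.
\end{proof}

\begin{Lemma}[Lower bound of the density]\label{Lvac}
We have $\rho\ge c$ on $[0,T]\times\T^N$. Moreover,
\begin{equation}\label{sqrtq}
\sup_{0\le t\le T}\|w\|_{q,\rho}\le C\sqrt q\qquad\text{for all }q\ge2,
\end{equation}
with $C$ independent of $q$.
\end{Lemma}

\begin{proof}
Since $\|g\|_{q,\rho}\le\max\{1,M\}\|g\|_\infty$, estimate \eqref{sqrtq} follows from \eqref{wq} and \eqref{thinf}. Put
\[
\phi=-\log\rho,\qquad \Gamma(t)=8+\max\{0,\max_x\phi(t,x)\}.
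\]
At each time we use \eqref{sqrtq} with $q=\Gamma(t)$. This gives the unweighted bound
\begin{equation}\label{w8}
\|w(t)\|_8\le\|w(t)\|_q\le e^{\Gamma(t)/q}\|w(t)\|_{q,\rho}\le C\sqrt{\Gamma(t)} .
\end{equation}
The first equation of \eqref{cons} implies
\[
\phi_t-\Delta\phi=\dv w-w\cdot\nabla\phi-|\nabla\phi|^2\le\dv w+\tfrac14|w|^2 .
\]
For $N\le3$ and $0<t\le T_0$, the heat semigroup satisfies
\[
\|e^{t\Delta}\dv w\|_\infty\le Ct^{-11/16}\|w\|_8,\qquad \|e^{t\Delta}|w|^2\|_\infty\le Ct^{-3/8}\|w\|_8^2 .
\]
By comparison and \eqref{w8},
\[
\Gamma(t)\le C+C\int_0^t(t-s)^{-11/16}\,\Gamma(s)\,ds .
\]
The kernel belongs to $L^{4/3}(0,T_0)$, so $\Gamma(t)^4\le C+C\int_0^t\Gamma^4ds$. Gronwall's inequality gives $\Gamma\le C$.
\end{proof}

From now on the weight $\rho$ is harmless. We shall use three classical facts \cite{LSU,Lie}. Here $L^r_{t,x}$ denotes the space-time Lebesgue space, and $\cC^s=C^{s,s/2}$ the parabolic H\"older space.
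\begin{itemize}
\item[(P1)] Let $1<r<\infty$ and $g|_{t=0}=0$. If $g_t-\Delta g=\dv G$, then $\|\nabla g\|_{L^r_{t,x}}\le C\|G\|_{L^r_{t,x}}$. If $g_t-\Delta g=h$, then $\|(g_t,\nabla^2g)\|_{L^r_{t,x}}\le C\|h\|_{L^r_{t,x}}$. For $r>N+2$ there is $\omega\in(0,1)$ such that $g$ is bounded in $\cC^{\omega}$ in the first case and in $\cC^{1+\omega}$ in the second.
\item[(P2)] Let $g$ be a bounded solution of $g_t-\dv(a\nabla g)+\mathbf b\cdot\nabla g=h$, where $a>0$. Suppose that $a$, $1/a$, $\mathbf b$ are bounded and $h\in L^r_{t,x}$ with $r>(N+2)/2$. Then $g$ is bounded in some $\cC^\omega$ away from the initial time.
\item[(P3)] If in addition $a,\mathbf b,h,G\in\cC^{j+\omega}$, where $j\ge0$ is an integer, then bounded solutions of the same equation with right side $h+\dv G$ are bounded in $\cC^{j+1+\omega}$ away from the initial time. For $g_t-\Delta g=h$ the bound holds in $\cC^{j+2+\omega}$.
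\end{itemize}

\begin{Lemma}[Upper bound of the temperature]\label{Lup}
We have $\theta\le C$ on $[0,T]\times\T^N$.
\end{Lemma}

\begin{proof}
Let $r=26/5$. By \eqref{key}, \eqref{thinf} and Lemma \ref{Lvac},
\[
\int_0^T\!\!\int\theta^r\,dt\le\sup_t\|\theta\|^2\int_0^T\|\theta\|_\infty^{16/5}dt\le C,\qquad \sup_t\|U\|_{2r}\le C .
\]
Thus $\mathbb F$ is bounded in $L^r_{t,x}$. Since $r<6$, the initial values of $\nabla J$ and $\nabla^2\rho$ are bounded in $L^r$. Applying (P1) to \eqref{cons}, we bound first $\nabla J$ and then $\nabla^2\rho$ in $L^r_{t,x}$. The identities
\begin{equation}\label{ids}
\nabla w=\rho^{-1}\nabla J-w\otimes\ell,\qquad \nabla\ell=\rho^{-1}\nabla^2\rho-\ell\otimes\ell
\end{equation}
then bound $\nabla U$ in $L^r_{t,x}$, and so $f$ in $L^{13/5}_{t,x}$. Take $b=13/5$ in \eqref{duh}. The kernel $t^{-15/26}$ belongs to the dual space $L^{13/8}(0,T_0)$, and H\"older's inequality gives the result.
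\end{proof}

\begin{Lemma}[Higher regularity]\label{Lhigh}
For all $j\ge0$ and $\tau\in(0,T)$, we have $\|(\rho,u,\theta)\|_{C^j([\tau,T]\times\T^N)}\le C_{j,\tau}$.
\end{Lemma}

\begin{proof}
Each step below is performed away from the initial time, and shortens the time interval by an arbitrarily small amount on the left.

By \eqref{sqrtq} and Lemma \ref{Lup}, $\mathbb F$ is bounded in $L^r_{t,x}$ for all $r<\infty$. By (P1), the same is true of $\nabla J$ and $\nabla^2\rho$, and $(\rho,J)$ is bounded in $\cC^{1+\omega}\times\cC^\omega$ for some $\omega$. Hence $U$ is bounded. By \eqref{ids}, $f$ is bounded in every $L^r_{t,x}$. Write \eqref{temp} as
\begin{equation}\label{temp2}
\theta_t-\dv(a\nabla\theta)+(u-a\ell)\cdot\nabla\theta=\frac f{C_v},\qquad a=\frac{k(\rho,\theta)}{C_v\rho}.
\end{equation}
The pair $(\rho,\theta)$ stays in a compact subset of $(0,\infty)^2$, so (P2) applies. After decreasing $\omega$, we have the case $j=0$ of the following statement:
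\[
(\rho,J,\theta)\ \text{ is bounded in }\ \cC^{j+1+\omega}\times\cC^{j+\omega}\times\cC^{j+\omega}.
\]
Assume it for some $j$. Then $\mathbb F\in\cC^{j+\omega}$, and (P3) applied to \eqref{cons} gives $J\in\cC^{j+1+\omega}$ and then $\rho\in\cC^{j+2+\omega}$. Hence $u=(J-\nabla\rho)/\rho\in\cC^{j+1+\omega}$. The coefficients and the right side of \eqref{temp2} now belong to $\cC^{j+\omega}$, so $\theta\in\cC^{j+1+\omega}$. Induction completes the proof.
\end{proof}

\noindent{\bf Proof of Proposition \ref{Papr} and Theorem \ref{T1}.}
Proposition \ref{Papr} follows from Lemmas \ref{Llow}, \ref{Lkey} and \ref{Lvac}--\ref{Lhigh}. Let $T^*$ be the maximal existence time of the solution given by Proposition \ref{Ploc}, and suppose that $T^*<\infty$. Proposition \ref{Papr} with $T_0=T^*$ gives bounds that are uniform in $T<T^*$. The solution therefore extends smoothly to $t=T^*$, with $\rho,\theta>0$. Proposition \ref{Ploc} continues it beyond $T^*$, a contradiction. Estimate \eqref{bounds} is part of Proposition \ref{Papr}. \qed

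\section{Proof of Theorem 1.2}

We keep $\nu=R=1$ and assume $\inf k>0$. After a Galilean transformation we may suppose that $u_\infty=0$. Set $\zeta=\theta-\theta_\infty$. The conservation laws and $\int\rho\ell=0$ give
\begin{equation}\label{means}
\int\rho U=0,\qquad C_v\int\rho\zeta=-\frac12\int\rho(|u|^2+|\ell|^2).
\end{equation}
Define
\[
\cN^2=\|U\|_{H^1}^2+\|\zeta\|^2,\qquad \cQ=\|U\|_{H^2}^2+\|\zeta\|_{H^1}^2 .
\]
All constants in this section are independent of time. The main step is the following decay estimate.

\begin{Proposition}[Decay estimates]\label{Pdec}
There is $t_*\ge0$ such that, for all $t\ge t_*$,
\begin{equation}\label{dec}
\frac M2\le\rho\le2M,\qquad \cN(t)^2+\int_t^\infty\cQ\,ds\le Ce^{-ct}.
\end{equation}
\end{Proposition}

We prove it by two lemmas. The first shows that the solution comes arbitrarily close to equilibrium.

\begin{Lemma}\label{Lgood}
We have $\liminf_{t\to\infty}\cN(t)=0$.
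\end{Lemma}

\begin{proof}
Dividing \eqref{temp} by $\theta$ gives the entropy identity
\[
\frac{d}{dt}\int\rho(C_v\log\theta-\log\rho)=\int\Big(\frac{2\rho|\D u|^2}{\theta}+\frac{k|\nabla\theta|^2}{\theta^2}\Big).
\]
The total entropy is at most $E_0+1$. Hence
\begin{equation}\label{entr}
\int_0^\infty\!\!\int\Big(\frac{\rho|\D u|^2}{\theta}+|\nabla\log\theta|^2\Big)dt\le C .
\end{equation}
Write $\langle g\rangle_T=T^{-1}\int_0^Tg\,dt$. By Lemma \ref{LB} and \eqref{Uq} with $q=2$,
\begin{equation}\label{avg}
\Big\langle\int\rho\big(\theta^{2+\delta}+|\nabla U|^2\big)\Big\rangle_T\le C\qquad(T\ge1).
\end{equation}

Let $\bar\theta=M^{-1}\int\rho\theta$ and $\Xi=\int\rho(\theta-\bar\theta)^2$. For $a,b>0$ we have
\[
|a-b|^2\le\eta(a^{2+\delta}+b^{2+\delta})+\eta^{-2/\delta}|\log a-\log b|^2,
\]
as one sees by comparing $\max\{a,b\}$ with $\eta^{-1/\delta}$. Using also $\|\rho\|\le C$ and the Poincar\'e--Sobolev inequality, we obtain
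\[
\Xi=\frac1{2M}\iint\rho(x)\rho(y)|\theta(x)-\theta(y)|^2dx\,dy\le\eta\int\rho\theta^{2+\delta}+C_\eta\|\nabla\log\theta\|^2 .
\]
By \eqref{entr} and \eqref{avg}, $\langle\Xi\rangle_T\to0$ as $T\to\infty$. By H\"older's inequality in space and time, also
\[
\Big\langle\int\rho\theta|\D u|\Big\rangle_T\le
\Big\langle\int\frac{\rho|\D u|^2}{\theta}\Big\rangle_T^{\frac\delta2}
\Big\langle\int\rho|\D u|^2\Big\rangle_T^{\frac{1-\delta}2}
\Big\langle\int\rho\theta^{2+\delta}\Big\rangle_T^{\frac12}\longrightarrow0 .
\]

From \eqref{wl}, and from \eqref{gq} with $g=\ell$ and $q=2$,
\begin{align}
\frac12\frac{d}{dt}\int\rho|w|^2+\int\rho|\nabla w|^2&=\int\rho\theta\dv w,\label{w2}\\
\frac12\frac{d}{dt}\int\rho|\ell|^2+\frac12\int\rho|\nabla\ell|^2&\le\frac12\int\rho|\nabla w|^2 .\label{l2}
\end{align}
Since $\int\rho\dv\ell=-\int\rho|\ell|^2\le0$, the right side of \eqref{w2} is at most
\[
\int\rho\theta\dv u+\int\rho(\theta-\bar\theta)\dv\ell\le C\int\rho\theta|\D u|+C\,\Xi^{1/2}\|\nabla U\|_{2,\rho}.
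\]
The time average of this bound tends to zero. Because $\int\rho|U|^2$ is bounded, \eqref{w2} and \eqref{l2} give $\langle\int\rho|\nabla U|^2\rangle_T\to0$. So there are times $t_n\to\infty$ at which
\[
\int\rho|\nabla U|^2+\Xi\longrightarrow0 .
\]

Next, $\int\rho|\ell|^4=-\int\rho\dv(|\ell|^2\ell)\le C\int\rho|\ell|^2|\nabla\ell|$, so that $\int\rho|\ell|^4\le C\int\rho|\nabla\ell|^2$. Therefore $\|\nabla^2\sqrt\rho(t_n)\|\to0$. Since $H^2\subset L^\infty$ and the mass is $M$, it follows that $\rho(t_n)\to M$ uniformly. Now \eqref{means} and Poincar\'e's inequality give $\|U(t_n)\|_{H^1}\to0$ and $\bar\theta(t_n)\to\theta_\infty$. Together with $\Xi(t_n)\to0$, this proves $\cN(t_n)\to0$.
\end{proof}

The second lemma provides a Lyapunov functional near equilibrium.

\begin{Lemma}\label{Llyap}
There are $\varepsilon_0>0$ and a functional $\cL$ such that, whenever $\cN\le\varepsilon_0$,
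\[
\frac M2\le\rho\le2M,\qquad c\cN^2\le\cL\le C\cN^2,\qquad \cL'+c\cQ\le0 .
\]
\end{Lemma}

\begin{proof}
The oscillation of $\log\rho$ is at most $C\|\ell\|_{H^1}$. So the bounds on $\rho$ hold if $\varepsilon_0\le1$ is small. By \eqref{means} and Poincar\'e's inequality,
\begin{equation}\label{P}
\|U\|\le C\|\nabla U\|,\qquad \|\zeta\|\le C\|\nabla\theta\|+C\|U\|^2 .
\end{equation}
In particular, $\cQ\le C(\|\nabla\theta\|^2+\|\nabla U\|_{H^1}^2)$. The quantity $\Pi=\int\rho\log(\rho/M)$ satisfies
\[
0\le\Pi\le C\|\ell\|^2,\qquad \Pi'=-\int\rho\dv u=-\int\rho\dv w-\int\rho|\ell|^2 .
\]
Define
\begin{gather*}
\cL_1=\frac12\int\rho\Big(|u|^2+|\ell|^2+\frac{C_v}{\theta_\infty}\zeta^2\Big)+\theta_\infty\Pi,\\
\cL_2=\frac12\int\rho(|w|^2+|\ell|^2)+\theta_\infty\Pi,\qquad \cL_3=\int\rho|\nabla U|^2 .
\end{gather*}
Combine \eqref{mech} with \eqref{temp} multiplied by $\zeta/\theta_\infty$. The terms $\int\rho\zeta\dv u$ cancel, and we obtain
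\[
\cL_1'+2\int\rho|\D u|^2+\frac1{\theta_\infty}\int k|\nabla\theta|^2=\frac1{\theta_\infty}\int\rho\big(2\zeta|\D u|^2-\zeta^2\dv u\big).
\]
The right side is at most $C(\|\zeta\|\|\nabla U\|_4^2+\|\nabla U\|\|\zeta\|_4^2)$. Hence
\begin{equation}\label{L1}
\cL_1'+c\|\nabla\theta\|^2\le C\cN\cQ .
\end{equation}
From \eqref{w2} and \eqref{l2},
\[
\cL_2'+\frac12\int\rho(|\nabla w|^2+|\nabla\ell|^2)\le\int\rho\zeta\dv w .
\]
Young's inequality and \eqref{P} then give
\begin{equation}\label{L2}
\cL_2'+c\|\nabla U\|^2\le C\|\nabla\theta\|^2+C\cN\cQ .
\end{equation}
In \eqref{U2} we use $\theta^2\le2\theta_\infty^2+2\zeta^2$, $\|U\|_\infty^2\le C\cQ$ and \eqref{P}. This yields
\begin{equation}\label{L3}
\cL_3'+c\|\nabla^2U\|^2\le C\big(\|\nabla\theta\|^2+\|\nabla U\|^2\big)+C\cN\cQ .
\end{equation}
Let $\cL=\cL_1+\eta_1\cL_2+\eta_2\cL_3$, where first $\eta_1$ and then $\eta_2$ are chosen small. Then $\cL$ is comparable to $\cN^2$, and \eqref{L1}--\eqref{L3} give $\cL'+c\cQ\le C\cN\cQ$. Decreasing $\varepsilon_0$ absorbs the right side.
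\end{proof}

\noindent{\bf Proof of Proposition \ref{Pdec}.}
By Lemma \ref{Lgood}, we can choose $t_*$ with $\cN(t_*)$ as small as we wish. As long as $\cN\le\varepsilon_0$, the functional $\cL$ decreases, so $\cN(t)\le C\cN(t_*)\le\varepsilon_0/2$. By continuity, $\cN\le\varepsilon_0$ on $[t_*,\infty)$. Since $\cQ\ge\cN^2\ge c\cL$, Lemma \ref{Llyap} gives \eqref{dec}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
For $t\ge t_*+1$, apply Duhamel's formula to $\zeta$ on $[t-1,t]$. By Lemma \ref{Lnash} with $b=2$, whose constant is now independent of $t$,
\[
\|\zeta(t)\|_\infty\le C\|\zeta(t-1)\|+C\int_{t-1}^t(t-s)^{-3/4}\|f(s)\|\,ds .
\]
Since $f=2|\D u|^2-\zeta\dv u-\theta_\infty\dv u$, we have $\|f\|\le C(\cQ+\cQ^{1/2})$. Integrating in $t$ and using \eqref{dec}, we find
\[
\int_n^{n+1}\big(\|\zeta\|_\infty+\cQ\big)dt\longrightarrow0\qquad\text{as }n\to\infty .
\]
So for all large $n$ there is $s_n\in[n,n+1]$ with $\cQ(s_n)\le1$ and $\|\zeta(s_n)\|_\infty\le\theta_\infty/2$. At these times, $\|\log\rho\|_{H^3}+\|u\|_{H^2}+\|\log\theta\|_\infty$ is bounded independently of $n$.

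Apply Proposition \ref{Papr} on $[s_n,s_n+3]$ with $\tau=1$. On $[n+2,n+3]$ it gives positive upper and lower bounds for $\rho$ and $\theta$, and bounds for all derivatives of the solution. These bounds are independent of $n$. Together with Theorem \ref{T1} on the remaining finite interval, they show that \eqref{bounds} is uniform in $T$ and that the solution is bounded in every $H^j$.

Finally, $\|(\rho-M,u,\zeta)\|\le C\cN\le Ce^{-ct}$ for $t\ge t_*$. The inequality $\|g\|_{H^j}\le C\|g\|^{1/2}\|g\|_{H^{2j}}^{1/2}$ and Sobolev's embedding now give \eqref{decay}. \qed

\end{document}
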